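\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\NS}{\mathsf{NS}}
\newcommand{\ff}{\mathsf{f}}
\newcommand{\sss}{\mathsf{s}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\hor}{\mathrm{hor}}
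\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{Counting rational curves on elliptic $K3$ surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the asymptotic number of integral rational curves of fixed fiber degree on every projective $K3$ surface with a semistable genus $1$ fibration. The curves are counted without multiplicities, and the surface need not be general. For fibrations with a section and $24$ nodal fibers, we prove that the genus $0$ multiple cover formula is asymptotically enumerative: once the fiber contributions are removed, the reduced Gromov-Witten invariant is asymptotic to the number of integral rational curves in almost every class, primitive or not. The multiple cover terms are needed for the agreement. They turn out to be terms of the singular series of a quadratic form. The proofs match a lower bound from Noether-Lefschetz theory over Hurwitz space with an upper bound from the Yau-Zaslow formula.
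\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $S$ be a nonsingular projective complex $K3$ surface. By a {\em rational curve} on $S$, we always mean an integral curve of geometric genus $0$. To an effective class $\beta\in\NS(S)$ are attached two numbers,
\[
I_\beta=\#\{\text{rational curves on $S$ of class }\beta\}\,,\qquad
N_\beta=\int_{[\Mbar_0(S,\beta)]^{\red}}1\,.
\]
Both are set to $0$ if $\beta$ is not effective. The reduced Gromov-Witten invariant $N_\beta$ is known. Let
\[
E(q)=\prod_{n\geq1}(1-q^n)^{24}\,,\qquad \Delta=qE\,,\qquad \frac1\Delta=\sum_{n}\pp(n)\,q^n\,.
\]
The {\em multiple cover formula} in genus $0$ states
\begin{equation}\label{mcf}
N_\beta=\sum_{k|\beta}\frac1{k^3}\,\pp\Big(\frac{\beta^2}{2k^2}\Big)\,.
\end{equation}
Formula \eqref{mcf} goes back to Yau-Zaslow \cite{YZ}. It was proven for primitive classes in \cite{Beau,BL} and for all classes in \cite{KMPS}. Oberdieck and Pandharipande \cite{OP} have recently derived the extension to all genera and all descendents from a conjectural families GW/PT correspondence.

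The invariants were introduced in order to compute $I_\beta$, about which much less is known. For the primitive class on a general polarized $K3$ surface, $I_\beta=N_\beta$ by a theorem of Chen \cite{Chen}. In general, $N_\beta$ also counts reducible and multiply covered curves, with weights which depend upon their unknown singularities, see \cite{Dedieu}. On a fixed surface, there are existence and density theorems for rational curves \cite{BT,CGL,CL}. We are not aware of an asymptotic formula in the literature, apart from the classical count of sections of an elliptic fibration. Our goal is to prove such a formula, and to relate it to \eqref{mcf}.

Let $\pi:S\to\p^1$ be a genus $1$ fibration with fiber class $\ff$. No section is required. We assume throughout that $\pi$ is {\em semistable}: the singular fibers lie over a set $\Sigma\subset\p^1$ of $\nu$ points and have Kodaira types $\mathrm{I}_{n_v}$ for $v\in\Sigma$. Let $\rho$ be the Picard rank, and let
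\[
W=\big(\ff^\perp\cap\NS(S)\big)/\BZ\ff\,,
\]
a negative definite lattice of rank $\rho-2$. To measure heights, fix any class $H$ in the dual lattice $\NS(S)^\vee$ with $H\cdot\ff=1$. Let $I_d(X)$ be the number of rational curves $R\subset S$ satisfying
\[
R\cdot\ff=d\,,\qquad R\cdot H\leq X\,.
\]

\begin{thm}\label{main}
Let $d\geq2$ be the fiber degree of a class in $\NS(S)$, and let $\kappa=\frac12(d\nu+\rho-26)$. As $X\to\infty$,
\[
I_d(X)\ \sim\ \frac1{d^3}\cdot\frac{\prod_v n_v^{d/2}}{d^{(22-\rho)/2}\,|\disc W|^{1/2}}\cdot\frac{(2\pi X)^\kappa}{\Gamma(\kappa+1)}\,.
\]
All but $o(X^\kappa)$ of the curves are immersed and transverse to the singular fibers.
\end{thm}

For $d=1$, the same formula counts the points of bounded height in the Mordell-Weil group. For the generic elliptic $K3$ surface with a section, Theorem \ref{main} reads
\[
I_d(X)\sim\frac{(2\pi X)^{12d-12}}{d^{13}\,(12d-12)!}\,.
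\]

The invariants $N_\beta$ grow exponentially in $\sqrt{\beta^2}$, since covers of singular fibers can be attached to every multisection. When there are $24$ nodal fibers, the attachments to a section are counted by $1/E$ \cite{BL}. For classes of fiber degree $d$, we therefore define {\em horizontal invariants} by
\[
\sum_{j\in\BZ}N^{\hor}_{\beta+j\ff}\,q^j=E(q)^d\sum_{j\in\BZ}N_{\beta+j\ff}\,q^j\,.
\]
Our second result shows that they are asymptotically enumerative, one class at a time.

\begin{thm}\label{enum}
Suppose $\pi$ has a section and $24$ nodal fibers. Fix $d\geq2$, and consider classes with $\beta\cdot\ff=d$.
\begin{enumerate}
\item[(i)] As $\beta^2\to\infty$, we have $N^{\hor}_\beta\asymp(\beta^2)^{12d-13}$ and $I_\beta\geq(1-o(1))\,N^{\hor}_\beta$.
\item[(ii)] For every $\beta$, we have
\[
I_{\beta+j\ff}\ \sim\ N^{\hor}_{\beta+j\ff}
\]
as $j\to\infty$ in a set of positive integers of density $1$.
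\end{enumerate}
\end{thm}

The terms $k>1$ of \eqref{mcf} are usually viewed as corrections to be discarded before counting curves. Theorem \ref{enum} is false without them. On the generic elliptic $K3$ surface with a section, for example, they account for the fact that $5/8$ of the rational bisections have class divisible by $2$, see Section \ref{example}.

Both theorems are proven by matching two bounds. A rational multisection is a section of the base change of $S$ by a cover $\p^1\to\p^1$, and hence is a Noether-Lefschetz point of a Hurwitz space. Counting lattice points gives a lower bound, whose constant we identify with the Aspinwall-Morrison integral. The upper bound comes from the positivity of all contributions to $N_\beta$ in primitive classes. The main geometric step, Proposition \ref{fiberbound}, shows that {\em every} rational multisection, however singular, carries at least the expected number of fiber attachments. The two bounds coincide, so no information about the remaining configurations is needed.

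The use of Noether-Lefschetz theory to count rational curves in elliptic fibrations is due to Greer \cite{Greer1,Greer2}, who treats curves over lines in higher dimensional bases, following the ideas of \cite{MP}. Tayou and Tholozan \cite{TT} have proven that Noether-Lefschetz points equidistribute, over relatively compact subsets of the base, with respect to the top Chern form of the Hodge bundle. Proposition \ref{volume} is their volume computation with the constant made explicit, by a Gaussian integral of the kind used by Ashok-Douglas \cite{AD}. Lemma \ref{product} adapts the analysis of Bryan-Leung \cite{BL}.

Our results are asymptotic, concern genus $0$ only, and exclude additive fibers. They do not settle the higher genus conjecture studied in \cite{OP}. Open questions are collected in Section \ref{future}.

\section{Base change}\label{basechange}

\subsection{Overview}
We translate rational curves on $S$ into Hodge classes on a family of elliptic surfaces. The degree $d\geq2$ is fixed, and is the fiber degree of a class in $\NS(S)$. For a degree $2$ cohomology class $x$ on a surface, we write
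\[
Q(x)=-\tfrac12\,x\cdot x\,.
\]
A nondegenerate real quadratic space is always given the Lebesgue measure for which a lattice with Gram matrix $G$ has covolume $|\det G|^{1/2}$.

\subsection{Twists}\label{twists}
Let $J\to\p^1$ be the Jacobian fibration of $S$, with zero section $\sss$. The Lie algebra of $J$ is $\CO(-2)$, and $\omega_{S/\p^1}=\pi^*\CO(2)$.

A \v{C}ech cocycle on the base of a genus $1$ fibration with values in the Lie algebra exponentiates to a cocycle of translations. Regluing by these produces a {\em twist} of the fibration. We will use the following facts from Kodaira's theory, see \cite[Section 1.5]{FM}:
\begin{enumerate}
\item[$\bullet$] twisting does not change the underlying $C^\infty$ fibration,
\item[$\bullet$] $S$ is a twist of $J$,
\item[$\bullet$] only countably many cohomology classes give twists with a holomorphic section.
\end{enumerate}

\subsection{Lattices}
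Let $\CH\subset\Mbar_0(\p^1,d)$ be the open substack of maps $h:C\to\p^1$ with $C$ nonsingular and $h$ unramified over $\Sigma$. Its dimension is
\[
n=2d-2\,.
\]
For $h\in\CH$, let $Y=Y_h=C\times_{\p^1}S$, with projection $\varphi:Y\to S$ and fiber class $\ff_Y$. The surface $Y$ is nonsingular and simply connected, with $b_2=24d-2$ and $p_g=n+1$. Every section of $Y\to C$ has square $-2d$. Since $S$ has a $C^\infty$ section, so does $Y$. Hence
\[
L_S=\ff^\perp/\BZ\ff\qquad\text{and}\qquad L_Y=\ff_Y^\perp/\BZ\ff_Y\,,
\]
formed in integral cohomology, are even unimodular lattices of ranks $20$ and $24d-4$. The maps $\varphi^*$ and $\varphi_*$ between them are adjoint and satisfy $\varphi_*\varphi^*=d$. The sublattice $W\subset L_S$ is primitive.

\begin{lemma}\label{surj}
The map $\varphi_*:\ff_Y^\perp\to\ff^\perp$ is surjective.
\end{lemma}

\begin{proof}
Choose a closed topological disk $D\subset\p^1$ which contains $\Sigma$ in its interior and avoids the branch points of $h$. The complement of a fiber outside $D$ retracts onto $\pi^{-1}(D)$. By the Gysin sequence, $H_2(\pi^{-1}(D),\BZ)$ surjects onto $\ff^\perp$. The inclusion $\pi^{-1}(D)\subset S$ lifts to $Y$, and the lift misses a fiber.
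\end{proof}

Let $\CP_h$ be the set of classes $\gamma\in H^2(Y,\BZ)$ satisfying
\[
\gamma\cdot\ff_Y=1\,,\qquad\varphi_*\gamma\in\NS(S)\,,
\]
taken modulo the components of the fibers. Let $V_h\subset H^2(Y,\BR)$ be the orthogonal complement of the components of the fibers, of $\varphi^*H$, and of the pullback of the transcendental lattice of $S$. Orthogonal projection defines a map $\pr:\CP_h\to V_h$.

\begin{lemma}\label{lattice}
The space $V_h$ has dimension $2\kappa$, and the following properties hold.
\begin{enumerate}
\item[(a)] The image of $\pr$ is a translate of a lattice. The number of elements of $\CP_h$ per unit volume is
\[
\delta=\frac{\prod_v n_v^{d/2}}{d^{(22-\rho)/2}\,|\disc W|^{1/2}}\,.
\]
\item[(b)] Sections $P$ of $Y\to C$ correspond bijectively to elements of $\CP_h$ with projection of type $(1,1)$. Moreover, $Q(\pr\,P)=\varphi_*P\cdot H+O(1)$, uniformly in $h$ and $P$.
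\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\gamma_0\in H^2(Y,\BZ)$ with $\gamma_0\cdot\ff_Y=1$ and $\beta\in\NS(S)$ with $\beta\cdot\ff=d$. Then $\beta-\varphi_*\gamma_0\in\ff^\perp$, so $\CP_h$ is nonempty by Lemma \ref{surj}. It is a torsor under $M/\Lambda_Y$, where
\[
M=\varphi_*^{-1}(W)\subset L_Y\,,\qquad \Lambda_Y=\bigoplus_v A_{n_v-1}^{\oplus d}\,,
\]
and $V_h$ is isometric to the orthogonal complement of $\Lambda_Y$ in $M_\BR$.

The lattice $M$ is the orthogonal complement of $\varphi^*(W^\perp)$, which has rank $22-\rho$ and is primitive by Lemma \ref{surj}. Therefore $|\disc M|=d^{22-\rho}|\disc W|$, and
\[
\dim V_h=(24d-4)-(22-\rho)-d(24-\nu)=2\kappa\,.
\]
Let $\Lambda_Y'$ be the saturation of $\Lambda_Y$ in $M$. The projection of $M$ has covolume $\covol(M)/\covol(\Lambda'_Y)$, and the nonempty fibers of $\pr$ have $[\Lambda_Y':\Lambda_Y]$ elements. So $\delta=\covol(\Lambda_Y)/\covol(M)$, which proves (a).

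For $\gamma\in\CP_h$, the difference $\gamma-\pr\,\gamma$ lies in the span of $\varphi^*H$ and the fiber components. Hence $\gamma$ is algebraic exactly when $\pr\,\gamma$ has type $(1,1)$. A line bundle of fiber degree $1$ is equivalent, modulo fiber components, to a unique section $P$. Write
\[
P-\pr\,P=u+(\varphi_*P\cdot H)\,\ff_Y\,.
\]
Then $u\cdot\varphi^*H=0$, so $u$ is determined by the list of components which $P$ meets. Taking squares yields the estimate in (b).
\end{proof}

\subsection{Regular sections}\label{regular}
Let $V$ be either of the following real variations of Hodge structure over $\CH$:
\[
V_h\qquad\text{or}\qquad V'_h=\ker\big(\varphi_*:H^2(Y,\BR)\to H^2(S,\BR)\big)\,.
\]
In both cases, $Q$ is positive definite on $V^{1,1}_\BR$, and $V^{2,0}$ is the orthogonal complement in $H^{2,0}(Y)$ of the pullback of the symplectic form. In particular, the rank of $V^{2,0}$ is $n=\dim\CH$.

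Let $\CE\to\CH$ be the total space of $V^{1,1}_\BR$. Over a simply connected chart of $\CH$, parallel transport defines a map
\[
\Psi:\CE\to V
\]
to a fixed fiber. The source and target have the same dimension. We call a point of $\CE$ {\em regular} if $d\Psi$ is invertible there. Equivalently, $(h,x)$ is regular if there is no nonzero tangent vector to $\CH$ along which $x$ remains of type $(1,1)$ to first order. A section $P$ of $Y_h$ is {\em regular} if its projection to $V$ is.

\begin{lemma}\label{immersed}
If $P$ is regular, then $g=\varphi\circ P:C\to S$ is an immersion and is birational onto its image.
\end{lemma}

\begin{proof}
A first order deformation of $g$ induces a deformation of $h$ along which $P$ deforms. The class of $P$ then stays of type $(1,1)$, so the deformation of $h$ is trivial. Since $P^2<0$, the deformation of $g$ is trivial. Hence the normal sheaf of $g$ has no sections, and so has no torsion. An immersion of $\p^1$ cannot factor through a cover $\p^1\to\p^1$ of degree greater than $1$.
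\end{proof}

Distinct regular pairs $(h,P)$ therefore give distinct rational curves of fiber degree $d$. These curves are transverse to the singular fibers because $h\in\CH$.

\section{The Noether-Lefschetz volume}

\subsection{Chern forms}
The measure $\mu=|\Psi^*\vol|$ is defined globally on $\CE$ and is carried by the regular points. Let $c_n$ be the top Chern form of $V^{2,0}$ for the Hodge metric, and let $2r$ be the rank of $V$.

\begin{prop}\label{volume}
We have $\displaystyle\mu\{Q\leq1\}=\frac{(2\pi)^r}{\Gamma(r+1)}\int_\CH c_n$.
\end{prop}

\begin{proof}
Choose local $C^\infty$ frames $e_i$ of $V^{2,0}$ and $u_l$ of $V^{1,1}_\BR$ with $e_i\cdot\bar e_j=\delta_{ij}$ and $u_l\cdot u_m=-\delta_{lm}$. The forms $A_{il}=\nabla e_i\cdot u_l$ have type $(1,0)$. By Griffiths' formula, $V^{2,0}$ has curvature matrix $\sum_lA_{il}\wedge\bar A_{jl}$. By transversality, $e_i\cdot\nabla e_j=0$. After differentiating, we find
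\begin{equation}\label{integrable}
\sum_lA_{il}\wedge A_{jl}=0\,.
\end{equation}
At the point $\sum_lx_lu_l\in\CE$, we have $e_i\cdot d\Psi=-\alpha_i$, where $\alpha_i=\sum_lx_lA_{il}$. Hence
\[
\mu=\prod_{i=1}^n\big(\sqrt{-1}\,\alpha_i\wedge\bar\alpha_i\big)\wedge\prod_ldx_l\,.
\]
We integrate over the fibers of $\CE$ against $e^{-2\pi Q}=e^{-\pi|x|^2}$ by Wick's formula. The contractions of $\alpha_i$ with $\alpha_j$, and their conjugates, vanish by \eqref{integrable}. The remaining contractions sum to
\[
\det\Big(\frac{\sqrt{-1}}{2\pi}\sum_lA_{il}\wedge\bar A_{jl}\Big)=c_n\,.
\]
So $\int_\CE e^{-2\pi Q}d\mu=\int_\CH c_n$. The result follows from the scaling $\mu\{Q\leq t\}=t^r\mu\{Q\leq1\}$.
\end{proof}

\subsection{The Aspinwall-Morrison integral}
Let $p:\CC\to\Mbar_0(\p^1,d)$ be the universal curve, with universal map $h:\CC\to\p^1$. The Aspinwall-Morrison formula \cite{AM,Manin,Voisin} is the evaluation
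\begin{equation}\label{am}
\int_{\Mbar_0(\p^1,d)}c_{2d-2}\big(R^1p_*h^*\CO(-1)^{\oplus2}\big)=\frac1{d^3}\,.
\end{equation}

\begin{prop}\label{chern}
We have $\displaystyle\int_\CH c_n=\frac1{d^3}$.
\end{prop}

\begin{proof}
The sheaf
\[
\CF=p_*\big(\omega_p\otimes h^*\CO(2)\big)=\big(R^1p_*h^*\CO(-2)\big)^\vee
\]
is locally free on $\Mbar_0(\p^1,d)$. Over $\CH$, it is the Hodge bundle $H^{2,0}(Y_h)$, the orthogonal sum of $V^{2,0}$ and a flat line bundle. So $c_n$ is also the $n$-th Chern form of $\CF$.

Choose a generically finite map $B\to\Mbar_0(\p^1,d)$ from a nonsingular projective variety for which the complement of the preimage of $\CH$ has normal crossings and the local monodromies are unipotent. The Chern forms of a Hodge bundle then compute the Chern numbers of its canonical extension, by \cite[Corollary 5.23]{CKS} and \cite[Theorem 5.20]{Kol1}. We claim the canonical extension is $\CF_B$.

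Since both are locally free, the claim can be checked at the general points of the boundary divisors. There, $\CC_B$ is locally the quotient of a nonsingular variety by a finite cyclic group. Since $\pi$ is semistable, $\CY=\CC_B\times_{\p^1}S$ is locally a finite quotient of a nonsingular variety or of a hypersurface
\[
\xi\eta=g(z_1,\ldots,z_m)\,,\qquad g\neq0\,.
\]
Such a hypersurface is the total space of a deformation of an $A$-type surface singularity, so has rational singularities \cite{Elkik}. Hence $\CY$ has rational singularities, and the direct image of $\omega_{\CY/B}$ may be computed on a resolution. By \cite[Theorem 2.6]{Kol2}, the direct image is the canonical extension. It is also $\CF_B$, because $\omega_{S/\p^1}=\pi^*\CO(2)$.

Finally, the Euler sequence on $\p^1$ yields
\[
0\to\CO\to R^1p_*h^*\CO(-2)\to R^1p_*h^*\CO(-1)^{\oplus2}\to0\,.
\]
Since $n$ is even, $\int c_n(\CF)$ equals \eqref{am}.
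\end{proof}

\section{Fiber contributions}\label{fibers}

\subsection{Overview}
By a {\em vertical divisor}, we mean an effective divisor, possibly zero, supported on singular fibers. Let $R\subset S$ be a rational curve of fiber degree $d$, and let $Z$ be a vertical divisor. Since $S$ is not uniruled, the stable maps with image cycle $R+Z$ form an open and closed substack
\[
M(R+Z)\subset\Mbar_0(S,[R+Z])\,.
\]
Let $\langle R+Z\rangle$ be the degree of its reduced virtual class. The same notation will be used on $J$, with a subscript.

Let $\Lambda=\bigoplus_vA_{n_v-1}\subset\NS(J)$ be spanned by the fiber components disjoint from $\sss$. For a linear form $\ell:\Lambda\to\BZ$, let
\[
\theta_\ell(q)=\sum_{\lambda\in\Lambda}q^{Q(\lambda)+\ell(\lambda)}\,.
\]

\begin{prop}\label{fiberbound}
The numbers $\langle R+Z\rangle$ are nonnegative. There are linear forms $\ell_1,\ldots,\ell_d$, taken from a finite set independent of $R$, for which the inequality
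\[
\sum_Z\langle R+Z\rangle\,q^{Z\cdot H}\ \geq\ \frac{\theta_{\ell_1}(q)\cdots\theta_{\ell_d}(q)}{E(q)^d}
\]
holds coefficient by coefficient.
\end{prop}

The curve $R$ may be tangent to the singular fibers or pass through their nodes. To remove these degeneracies, we will twist the surfaces $Y_h$ in directions which do not come from $S$. We therefore work in the complex analytic category. Two standard properties of virtual classes are required:
\begin{enumerate}
\item[$\bullet$] in a smooth family of targets, the virtual degree is constant on any open part of the relative moduli space which is proper over the base,
\item[$\bullet$] by Siebert's formula \cite{Siebert}, the virtual class of a projective Deligne-Mumford stack depends only upon the stack and upon the rank and Chern classes of the virtual tangent bundle.
\end{enumerate}

\subsection{Positivity}

\begin{lemma}\label{positive}
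If $\beta$ is a primitive class on a $K3$ surface, then every connected component of the moduli space of genus $0$ stable maps of class $\beta$ has nonnegative reduced degree.
\end{lemma}

\begin{proof}
Deform to a nearby $K3$ surface with Picard group $\BZ\beta$. There, every stable map of class $\beta$ is the normalization of an integral curve, so the moduli space is finite. The reduced degree of the component is the length of the part of this finite scheme which specializes to it.
\end{proof}

\subsection{The twisted families}\label{family}
Let $\CS\to\BC\times\p^1$ be the family of twists of $S$ by $t\in H^1(\p^1,\CO(-2))=\BC$. The Kodaira-Spencer class of $\CS$ is a nonzero multiple of $\ff\in H^1(S,\Omega_S)$. A class $\beta$ with $\beta\cdot\ff\neq0$ therefore does not stay of type $(1,1)$ to first order in $t$. As for twistor families \cite{MP}, $\Mbar_0(S,\beta)$ is then open and closed in the moduli space of stable maps to the threefold $\CS$, and the reduced class of $S$ is the virtual class of $\CS$.

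Let $h_0:\p^1\to\p^1$ be the cover defined by the normalization of $R$, and let $P$ be the corresponding section of the base change of $S$. Let $U$ be a small ball which is a chart of $\Mbar_0(\p^1,d)$ centered at $h_0$, with universal map
\[
h:U\times\p^1\to\p^1\,,\qquad(u,z)\mapsto h_u(z)\,.
\]
We do {\em not} assume $h_0\in\CH$. Since $h$ is a submersion,
\[
\CX_0=(U\times\p^1)\times_{\p^1}\CS
\]
is a manifold of dimension $2d+1$. It is fibered in curves of genus $1$ over $U\times\BC\times\p^1$.

Fix an isomorphism $h^*\CO(-2)\cong\CO(-2d)$. Pullback $h_u^*:H^1(\CO(-2))\to H^1(\CO(-2d))$ is injective. After shrinking $U$, choose a subspace $A\subset H^1(\CO(-2d))$ of dimension $n$ complementary to all the images. Represent the elements of $A$ by cocycles on an annulus over which all fibers are nonsingular. Regluing $\CX_0$ by $\epsilon\in A$ defines a smooth family of manifolds $\CX_\epsilon$. The surface in $\CX_\epsilon$ over $(u,t)$ is the twist of $Y_{h_u}$ by $h_u^*t+\epsilon$, and every twist occurs exactly once.

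Let $M_\epsilon$ be the moduli space of genus $0$ stable maps to $\CX_\epsilon$ of degree $1$ over $\p^1$. The virtual dimension is
\[
(2d+1-3)+(2-2d)=0\,.
\]
Every such map lies over a point $(u,t)$ and has image cycle $P'+Z'$, where $P'$ is a section and $Z'$ is a vertical divisor.

Composition with $\CX_0\to\CS$ is an \'etale map from $M_0$ to the moduli space of stable maps to $\CS$, since it is the base change of $U\to\Mbar_0(\p^1,d)$. It identifies $M(R+Z)$ with an open and closed substack
\[
\CK\subset M_0
\]
of maps with horizontal part $P$. The two virtual tangent bundles differ by the cohomology of $T_{U\times\p^1}-h^*T_{\p^1}$ along the curves, which is a trivial class on the reduction of $\CK$. By Siebert's formula, the virtual degree of $\CK$ is $\langle R+Z\rangle$.

\subsection{Product structure}
Consider a cycle $P'+Z'$ on $\CX_\epsilon$ over a point $(u,t)$ with $h_u\in\CH$. Divide the set $h_u^{-1}(\Sigma)$ into $d$ {\em layers}, each mapping bijectively to $\Sigma$. Near a point of $h_u^{-1}(v)$, the map $h_u$ and the section $P'$ identify the surface with a neighborhood of the fiber of $J$ over $v$, and identify $P'$ with $\sss$. The part of $Z'$ in the $i$-th layer then determines a vertical divisor $Z_i$ on $J$.

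\begin{lemma}\label{product}
Suppose $P'$ is an isolated point of $M_\epsilon$, with scheme structure $M(P')$. The open and closed substack of $M_\epsilon$ with cycle $P'+Z'$ is isomorphic to
\[
M(P')\times\prod_{i=1}^dM_J(\sss+Z_i)\,.
\]
Its virtual class is the product of the fundamental class of $M(P')$ with the reduced classes of the other factors.
\end{lemma}

\begin{proof}
Let $g:\CC\to\CX_\epsilon$ be a family of such stable maps over a germ $T$. Away from the singular fibers, $\CC\to T\times\p^1$ is an isomorphism, so $g$ is a section $\sigma$ there. We claim $\sigma$ extends across each singular fiber.

Locally, the target is $T\times J_D$, where $J_D$ is the part of $J$ over a disk $D$ centered at $v$. Over the punctured disk, we can write $\sigma=\exp(\xi)$ with $\xi$ nilpotent. We must show that the polar part of $\xi$ vanishes, for which we may assume $T$ is Artinian with maximal ideal $\mathfrak m$. The line bundle $\det Rg_*\CO_\CC$ on $T\times J_D$ restricts to $\CO(\sigma)$ over the punctured disk. Its difference from the constant deformation is the exponential of an element of
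\[
\mathfrak m\otimes H^1(J_D,\CO)=\mathfrak m\otimes H^0(D,\CO(-2))\,.
\]
By Abel's theorem, the latter element restricts to $\xi$. The claim is proven.

The extended section is a $T$-point of $M(P')$. Translation by a local section is an automorphism of $T\times J_D$. Over each disk, translate $g$ by $-\sigma$. The result agrees with $\sss$ away from the center. The disks of the $i$-th layer can therefore be glued into $\sss$ to give a $T$-point of $M_J(\sss+Z_i)$. The construction is reversible: by the same claim and the rigidity of $\sss$, every family in $M_J(\sss+Z_i)$ agrees with $\sss$ away from the singular fibers.

Over the reduction of the moduli space, the domain is a fixed $\p^1$ with trees attached. By the normalization sequence, the virtual tangent bundle is the sum of a trivial class and one term for each tree. These terms depend only upon neighborhoods of the singular fibers, so they agree on the two sides of the isomorphism. We conclude by Siebert's formula.
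\end{proof}

\subsection{Proof of Proposition \ref{fiberbound}}
The proof has three steps.

\vspace{6pt}
\noindent{\bf Step A.} {\em For almost all $\epsilon\in A$, every point of $M_\epsilon$ satisfies $h_u\in\CH$.}
\vspace{4pt}

Let $U'\subset U$ be the locus where $h_u\notin\CH$. It is analytic of dimension at most $n-1$. Consider the image in $U'\times\BC\times A$ of the part of $\bigcup_\epsilon M_\epsilon$ lying over $U'$. The image is a countable union of locally closed submanifolds. Its fibers over $U'$ are countable, by Section \ref{twists} applied to the minimal resolution of $Y_{h_u}$. Each submanifold thus has dimension at most $n-1$, so the projection to $A$ has measure zero.

\vspace{6pt}
\noindent{\bf Step B.} {\em For all small $\epsilon$, there is a section $P_\epsilon\in M_\epsilon$, and $P_\epsilon\to P$ as $\epsilon\to0$.}
\vspace{4pt}

Let $\widetilde U\to U$ be a finite surjective map from an irreducible germ over which the points of $h_u^{-1}(\Sigma)$ are single valued. Locally on $\p^1$, the section $P$ extends to sections of $Y_{h_u}$ depending holomorphically on $\tilde u\in\widetilde U$. The extension is clear where $P$ avoids the nodes of the fibers. At a node, $\pi$ has the form $\xi\eta$ in local coordinates, and
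\[
h_u(z)=\text{unit}\cdot\prod_{l=1}^e\big(z-z_l(\tilde u)\big)\,.
\]
If $\xi=z^i\xi_0(z)$ along $P$, with $\xi_0$ a unit, we take $\xi=\xi_0(z)\prod_{l\leq i}(z-z_l)$ and $\eta=h_u/\xi$.

Use a finite cover of $\p^1$ whose overlaps avoid the singular fibers. The local extensions differ by the exponential of a cocycle with values in $\CO(-2d)$, which vanishes at the center of $\widetilde U$. They therefore glue to a section of a twist of $Y_{h_u}$. Writing the twisting class as $h_u^*t+\epsilon$, we obtain a holomorphic map of germs
\[
\epsilon:\widetilde U\to A\,.
\]
Since $P$ is an isolated point of $M_0$, the fiber over $0$ is a single point. The source and target both have dimension $n$, so the map is finite and surjective.

\vspace{6pt}
\noindent{\bf Step C.} {\em Conservation of the virtual degree.}
\vspace{4pt}

The stack $\CK$ is compact and open in $M_0$. It therefore has a neighborhood in $\bigcup_\epsilon M_\epsilon$ which is proper over a ball in $A$ and has central fiber $\CK$. Each fiber $\CK_\epsilon$ is open and closed in $M_\epsilon$ and has virtual degree $\langle R+Z\rangle$.

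Take $\epsilon$ as in Step A. The sections occurring in $\CK_\epsilon$ are isolated. Indeed, the trees can be carried along any motion of a section, while $\CK_\epsilon$ is compact, $U\times\BC$ is Stein, and sections are rigid in their surfaces. By Lemmas \ref{positive} and \ref{product}, every connected component of $\CK_\epsilon$ has nonnegative degree.

Let $Z'$ be a vertical divisor on the surface containing $P_\epsilon$ whose image in $S$ is $Z$. By Step B and Gromov compactness, all stable maps with cycle $P_\epsilon+Z'$ lie in $\CK_\epsilon$ for small $\epsilon$. Hence
\begin{equation}\label{localbound}
\langle R+Z\rangle\ \geq\ \sum_{Z'\mapsto Z}\ \prod_{i=1}^d\langle\sss+Z_i\rangle_J\,.
\end{equation}

In each layer, $P_\epsilon$ matches the components of the singular fibers of $J$ with those of $S$. There are finitely many such matchings. We choose a sequence $\epsilon\to0$ along which they are constant, so the same matchings serve for all $Z$. If $Z_i$ has class $j\ff+\lambda$ with $\lambda\in\Lambda$, then its image in $S$ has $H$-degree $j+\ell_i(\lambda)$, where $\ell_i$ depends only upon the matching.

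Every effective divisor of class $\sss+j\ff+\lambda$ on $J$ has horizontal part $\sss$. By \eqref{mcf} for primitive classes,
\[
\sum_{Z_i}\langle\sss+Z_i\rangle_J\,q^{j+\ell_i(\lambda)}
=\sum_{j,\lambda}\pp\big(j-1-Q(\lambda)\big)\,q^{j+\ell_i(\lambda)}
=\frac{\theta_{\ell_i}(q)}{E(q)}\,.
\]
Summing \eqref{localbound} over $Z$ completes the proof. \qed

\section{Proof of Theorem \ref{main}}

\subsection{Lower bound}\label{lower}
Let $V=V_h$. The points of $\CE$ with nontrivial automorphisms have measure zero.\footnote{For $d=2$, the involution of the general cover acts on $V'_h$ by $-1$.} By Propositions \ref{volume} and \ref{chern}, we can choose finitely many disjoint open sets
\[
O_j\subset\{Q<1\}\subset\CE
\]
of regular points, on each of which $\Psi$ is defined and injective, with total measure as close as we like to $d^{-3}(2\pi)^\kappa/\Gamma(\kappa+1)$.

By Lemma \ref{lattice}(a), at least $(1-o(1))\,\delta\,\mu(O_j)X^\kappa$ elements of $\CP_h$ project into $\sqrt X\cdot\Psi(O_j)$. By Lemmas \ref{lattice}(b) and \ref{immersed}, they yield distinct rational curves of fiber degree $d$ and $H$-degree at most $X+O(1)$. Hence
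\begin{equation}\label{lowerbound}
I_d(X)\ \geq\ (1-o(1))\,\frac\delta{d^3}\,\frac{(2\pi X)^\kappa}{\Gamma(\kappa+1)}\,,
\end{equation}
even if only immersed curves transverse to the singular fibers are counted.

\subsection{Upper bound}\label{upper}
Let $\ee(z)=e^{2\pi iz}$, and view $\Delta$ as a function of $\tau$ via $q=\ee(\tau)$. For a reduced fraction $b/m$, modularity gives
\begin{equation}\label{cusp}
\Delta\Big(\frac bm+iy\Big)\ \sim\ \ee\Big(-\frac{\bar b}m\Big)\,(my)^{-12}\exp\Big(-\frac{2\pi}{m^2y}\Big)\qquad\text{as } y\to0^+\,,
\end{equation}
where $b\bar b\equiv1\bmod m$.

Set $q=e^{-2\pi y}$. By \eqref{cusp}, $1/E(\zeta q)=o(1/E(q))$ for every root of unity $\zeta\neq1$. Consider a positive power of $1/E$, multiplied by any series with nonnegative coefficients convergent for $0<q<1$. The terms with exponents in a given residue class modulo $m$ then contribute asymptotically $1/m$ of the whole.

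A class with $\beta\cdot\ff=d$ and $\beta\cdot H\equiv1\bmod d$ is primitive. Let
\[
G(q)=\sum_{\beta\cdot\ff=d,\ \ \beta\cdot H\equiv1\ (d)}\pp(\beta^2/2)\,q^{\beta\cdot H}\,.
\]
By Lemma \ref{positive}, the coefficient $\pp(\beta^2/2)=N_\beta$ is at least the sum of $\langle R+Z\rangle$ over all cycles $R+Z$ of class $\beta$. For each linear form $\ell$,
\[
\theta_\ell(q)\sim y^{-(24-\nu)/2}\prod_vn_v^{-1/2}\,.
\]
Only finitely many $\ell$ occur in Proposition \ref{fiberbound}, so the estimates are uniform in $R$. We obtain
\begin{equation}\label{Glower}
G(q)\ \geq\ \frac{1-o(1)}d\cdot\frac{y^{-d(24-\nu)/2}}{\prod_vn_v^{d/2}\cdot\Delta(iy)^d}\ \sum_Rq^{R\cdot H}\,,
\end{equation}
where the sum is over all rational curves of fiber degree $d$.

To evaluate $G$, let $w$ be the projection of $\beta$ to $\langle H,\ff\rangle^\perp\cong W_\BQ$, and let $a=\beta\cdot H$. The classes of fiber degree $d$ are parameterized by the pairs $(w,a)$, with $w$ in a coset of $W$ and $a\in\BZ$, and
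\[
\tfrac12\beta^2=da-\tfrac12d^2H^2-Q(w)\,.
\]
For fixed $w$ and $a\equiv1\bmod d$, the integer $\beta^2/2$ runs through one residue class modulo $d^2$. Therefore
\begin{equation}\label{Gvalue}
G(q)\ \sim\ \frac1{d^2\,\Delta(iy/d)}\sum_wq^{Q(w)/d}\ \sim\ \frac{(d/y)^{(\rho-2)/2}}{d^2\,|\disc W|^{1/2}\,\Delta(iy/d)}\,.
\end{equation}
By \eqref{cusp}, the exponential factors cancel in the ratio
\[
\frac{\Delta(iy)^d}{\Delta(iy/d)}\sim d^{-12}\,y^{12-12d}\,.
\]
Combining \eqref{Glower} and \eqref{Gvalue}, we find
\begin{equation}\label{upperbound}
\sum_Re^{-2\pi y\,R\cdot H}\ \leq\ (1+o(1))\,\frac{d^{\rho/2-14}\prod_vn_v^{d/2}}{|\disc W|^{1/2}}\,y^{-\kappa}\ =\ (1+o(1))\,\frac\delta{d^3}\,y^{-\kappa}\,.
\end{equation}

\subsection{Conclusion}
By \eqref{lowerbound}, the inequality \eqref{upperbound} is an asymptotic equality. Karamata's Tauberian theorem then shows that \eqref{lowerbound} is also an asymptotic equality. The curves constructed in Section \ref{lower} already account for the main term, so the last claim of Theorem \ref{main} follows. \qed

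\section{Proof of Theorem \ref{enum}}

\subsection{Overview}
Now let $S=J$ have $24$ nodal fibers. We identify $L_S$ and $L_Y$ with the orthogonal complements of the zero section and the fiber, and we take $H=\sss+2\ff$. The classes of fiber degree $d$ are
\[
\beta=d\,\sss+w+a\ff\,,\qquad w\in W\,,\quad a=\beta\cdot H\in\BZ\,.
\]
Let
\[
r=12d-12\,,\qquad T=a-\frac{Q(w)}d=d+\frac{\beta^2}{2d}\,.
\]
We will bound $I_\beta$ from below by the circle method, and then find the same singular series in the multiple cover formula.

\subsection{The singular series}
The sections of $Y_h$ have the classes $\sss_Y+\gamma+Q(\gamma)\ff_Y$, with $\gamma\in L_Y$ of type $(1,1)$. Such a section pushes forward to $\beta$ exactly when
\[
\varphi_*\gamma=w\,,\qquad Q(\gamma)=a\,.
\]
The vector $x=\gamma-\varphi^*w/d$ then lies in the space $V'_h$, of dimension $2r$, and satisfies $Q(x)=T$. The condition $\varphi_*\gamma=w$ places $x$ in a coset of the lattice
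\[
L=L_Y\cap\ker\varphi_*\,,
\]
and the coset depends only upon $w$ modulo $d$. By Lemma \ref{surj}, $L$ has covolume $d^{10}$.

For $\alpha\in\BQ/\BZ$, let $g_w(\alpha)$ be the mean value of $\ee(\alpha Q(\gamma))$ over $\varphi_*^{-1}(w)\subset L_Y$. The singular series is
\[
\mathfrak S(\beta)=\sum_{\alpha\in\BQ/\BZ}g_w(\alpha)\,\ee(-\alpha a)\,.
\]

\begin{lemma}\label{gauss}
Let $b/m$ be a reduced fraction. Let $k=\gcd(m,d)$, $m=km'$, and $d=kd'$. Then $g_w(b/m)$ vanishes unless $k$ divides $w$, in which case
\[
g_w(b/m)=k^{10}\,m^{-r}\,\ee\Big(\frac{b\,\overline{d'}\,Q(w/k)}{m'}\Big)\,,\qquad d'\overline{d'}\equiv1\bmod m'\,.
\]
In particular, $|\mathfrak S(\beta)-1|<1/3$.
\end{lemma}

\begin{proof}
On an even unimodular lattice of rank $2e$, the mean value of $\ee(bQ/m)$ is $m^{-e}$. By Lemma \ref{surj}, we may compute $g_w(b/m)$ over the solutions of $\varphi_*\gamma\equiv w\bmod m$. Detect the congruence by characters and complete the square in $L_Y$. Since $Q(\varphi^*\xi)=dQ(\xi)$, we find
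\[
g_w(b/m)=m^{2-12d}\sum_{\xi\in L_S/mL_S}\ee\Big(\frac{-\bar b\,d\,Q(\xi)+\xi\cdot w}m\Big)\,.
\]
The quadratic term depends only upon $\xi$ modulo $m'$, so the sum vanishes unless $k$ divides $w$. In the latter case, completing the square modulo $m'$ evaluates the sum as $k^{20}(m')^{10}\,\ee(b\overline{d'}Q(w/k)/m')$.

For the final claim, the term $m=2$ is at most $1/4$ in absolute value. The terms $m\geq3$ contribute at most $\sum_{m\geq3}2^{10}m^{-11}<1/100$.
\end{proof}

The circle method for nondegenerate quadratic forms in at least $5$ variables \cite{Birch,HB} gives, for every smooth compactly supported function $\psi$ on $V'_h$,
\[
\sum_{x}\psi\big(x/\sqrt T\big)=\frac{T^{r-1}}{\covol(L)}\left(\mathfrak S(\beta)\int_{Q=1}\psi\,\frac{d\vol}{dQ}+o(1)\right)\qquad\text{as }T\to\infty\,.
\]
The sum is over the vectors of the coset with $Q(x)=T$. We repeat the argument of Section \ref{lower} for $V=V'_h$, using cutoff functions supported on disjoint open sets of regular points. By Propositions \ref{volume} and \ref{chern}, the total mass of $d\mu/dQ$ on $\{Q=1\}$ is $d^{-3}(2\pi)^r/\Gamma(r)$. Hence
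\begin{equation}\label{classlower}
I_\beta\ \geq\ (1-o(1))\,\frac{(2\pi)^r}{d^{13}\,\Gamma(r)}\,\mathfrak S(\beta)\,T^{r-1}\,.
\end{equation}

\subsection{The multiple cover terms}
For fixed $w$, let $F_w(\tau)=\sum_aN^{\hor}_\beta q^a$.

\begin{prop}\label{match}
For every $\alpha\in\BQ$, we have $\displaystyle\lim_{y\to0^+}y^rF_w(\alpha+iy)=d^{-13}g_w(\alpha)$. If $\alpha$ has denominator $m$, then only the term $k=\gcd(m,d)$ of \eqref{mcf} contributes to the limit.
\end{prop}

\begin{proof}
For $k$ dividing both $d$ and $w$, let $d'=d/k$ and $z_{k,j}=(k\tau+j)/d'$. Formula \eqref{mcf} yields
\begin{equation}\label{hecke}
F_w(\tau)=\sum_{k|(d,w)}\frac1{k^3d'}\sum_{j\bmod d'}\ee\big(Q(w/k)\,z_{k,j}\big)\,\frac{\Delta(\tau)^d}{\Delta(z_{k,j})}\,.
\end{equation}
Let $\tau=b/m+iy$. Then $z_{k,j}=b''/m''+ik^2y/d$, where $b''/m''$ is reduced and $m''$ is a multiple of $m/\gcd(m,k)$. By \eqref{cusp}, the term $(k,j)$ has order of magnitude
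\[
y^{-r}\exp\Big(\frac{2\pi d}y\Big(\frac1{(km'')^2}-\frac1{m^2}\Big)\Big)\,.
\]
Since $km''\geq\operatorname{lcm}(m,k)$, the term decays exponentially unless $k$ divides $m$ and $m''=m/k$.

In the remaining case, $b+jm''=b''d'$. As $b$ is prime to $m''$, so is $d'$, which means $k=\gcd(m,d)$. There is then a unique such $j$, and $b''\equiv b\overline{d'}\bmod m''$. The roots of unity in \eqref{cusp} for $\Delta(\tau)^d$ and $\Delta(z_{k,j})$ are both $\ee(-\bar bd'/m'')$, so they cancel. The term is asymptotic to
\[
\frac1{k^3d'}\Big(\frac{my}{d'}\Big)^{12}(my)^{-12d}\,\ee\Big(\frac{b''Q(w/k)}{m''}\Big)=d^{-13}\,g_w(b/m)\,y^{-r}\,,
\]
by Lemma \ref{gauss}.
\end{proof}

\subsection{Conclusion}
By \eqref{hecke}, the series
\[
q^{-Q(w)/d}F_w=\sum_aN^{\hor}_\beta q^T
\]
transforms with weight $r\geq12$ under a congruence subgroup and depends only upon $w$ modulo $d$. It is holomorphic at the cusps by Proposition \ref{match}, which also gives its values there. Up to a constant, its Eisenstein part is
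\[
d^{-13}\sum_{\alpha\in\BQ}g_w(\alpha)\,\ee\big(-\alpha Q(w)/d\big)\,\big(-i(\tau-\alpha)\big)^{-r}\,.
\]
The Lipschitz summation formula and Hecke's bound for cusp forms give
\begin{equation}\label{eisenstein}
N^{\hor}_\beta=\frac{(2\pi)^r}{d^{13}\,\Gamma(r)}\,\mathfrak S(\beta)\,T^{r-1}+O(T^{r/2})\,.
\end{equation}
Part (i) follows from \eqref{classlower}, \eqref{eisenstein}, and Lemma \ref{gauss}.

For part (ii), fix $w$. Adding fibers does not change $w$, so the argument of Section \ref{upper} applies with no sum over $w$ in \eqref{Gvalue}. For $q=e^{-2\pi y}$, we obtain
\[
\sum_aI_\beta\,q^a\ \leq\ (1+o(1))\,d^{-13}y^{-r}\ =\ (1+o(1))\sum_aN^{\hor}_\beta\,q^a\,.
\]
By part (i), $I_\beta-N^{\hor}_\beta\geq-o(a^{r-1})$. Hence $\sum_a|I_\beta-N^{\hor}_\beta|\,q^a=o(y^{-r})$. Taking $y=1/X$, we find
\[
\sum_{a\leq X}\big|I_\beta-N^{\hor}_\beta\big|=o(X^r)\,.
\]
Since $N^{\hor}_\beta\asymp a^{r-1}$, the ratio $I_\beta/N^{\hor}_\beta$ tends to $1$ along a set of density $1$. \qed

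\subsection{An example}\label{example}
Let $\rho=2$ and $\beta=2\sss+a\ff$. By Lemma \ref{gauss}, $g_0(1/2)=1/4$, so the mean value of $\mathfrak S(\beta)$ is $5/4$ for even $a$ and $3/4$ for odd $a$. Asymptotically, $5/8$ of the rational bisections therefore have class divisible by $2$. By Proposition \ref{match}, the bias comes entirely from the term $k=2$ of \eqref{mcf}.

The bias is visible in the first cases. In Weierstrass coordinates, the bisections are the curves $x=A(t)/B(t)$ with $\deg A\leq a$ and $\deg B\leq a-4$. For $a=4$ and $a=5$, the rational bisections are tangent at $2a-3$ points to the genus $10$ curve of points of order $2$. The number of such curves, with multiplicities, is predicted by de Jonqui\`eres' formula \cite[Chapter VIII]{ACGH}:
\[
\begin{array}{c|c|c|c}
a&\text{de Jonqui\`eres}&N^{\hor}_\beta&\text{term }k=1\text{ of }N^{\hor}_\beta\\ \hline
4&71136&69834&48576\\
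5&394752&394956&565248
\end{array}
\]

\section{Future directions and open problems}\label{future}

\subsection{Exceptional classes}
Our upper bound is an average over $a$. Can the exceptional set in Theorem \ref{enum}(ii) be removed, with a power saving in the error term?

\subsection{Additive fibers}
Semistability is used in Proposition \ref{chern} to identify the canonical extension of the Hodge bundle. A base change which ramifies over an additive fiber can have nonrational singularities, and the constant $1/d^3$ may then change. What replaces the Aspinwall-Morrison integral?

\subsection{Higher genus}
The multiple cover formula for curves of genus $g$ through $g$ points is among the unconditional results of \cite{OP}. The modular forms involved suggest that the number of integral multisections of genus $g$ through $g$ general points grows like $X^{\kappa+3g}$. A proof by the method above would require the analogue of Proposition \ref{chern} for a variation of mixed Hodge structure, which we have not established. We do not know whether the higher genus multiple cover terms are also explained by a singular series.

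\end{document}
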